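\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Multifrequency Anderson Localization\\ at Every Diophantine Frequency Vector}
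\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study discrete one-dimensional Schr\"odinger operators whose potential is a trigonometric polynomial in any number of frequencies. For every Diophantine frequency vector, we show that positivity of the Lyapunov exponent at all energies implies Anderson localization for almost all phases.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V$ be a real trigonometric polynomial on $\T^d=\R^d/\Z^d$, $d\ge1$, and let $H(x)$, $x\in\T^d$, act on $\ell^2(\Z)$ by
\[
  [H(x)u](n)=u(n+1)+u(n-1)+V(x+n\omega)u(n).
\]
The frequency vector $\omega$ is fixed throughout. It is Diophantine: for some $c_0,A_0>0$,
\[
  \dist(k\cdot\omega,\Z)\ge c_0|k|^{-A_0},\qquad k\in\Z^d\setminus\{0\}.
\]
We write $L(E)$ for the Lyapunov exponent (see Section~\ref{sec:transfer}) and prove the following.

\begin{theorem}\label{thm:main}
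  Suppose that $L(E)>0$ for all $E\in\R$. Then for almost every $x\in\T^d$ the operator $H(x)$ has pure point spectrum, and each eigenfunction $u$, with eigenvalue $E$, satisfies
  \[
    \lim_{|n|\to\infty}\frac{\log(|u(n)|^2+|u(n-1)|^2)}{2|n|}=-L(E).
  \]
\end{theorem}

By Herman's bound \cite{Her83}, the hypothesis holds whenever a vertex of the Newton polytope of $V$ carries a coefficient of modulus greater than one. For instance, the multifrequency almost Mathieu operator, with
\[
  V(x)=\sum_{i=1}^d2\lambda_i\cos2\pi x_i,\qquad \max_i|\lambda_i|>1,
\]
is localized for every Diophantine $\omega$ and almost every $x$.

Jitomirskaya \cite{Jit99} proved localization at every Diophantine frequency for the supercritical almost Mathieu operator. She suggested that positivity of the Lyapunov exponent at all energies should be enough for general quasiperiodic potentials \cite[Rem.~3]{Jit99}. Bourgain and Goldstein \cite{BG00} obtained this for analytic potentials (see \cite{Bou05} for general $d$), but only after removing a null set of frequencies that is not explicit. For $d=1$ the removal is now known to be unnecessary. At large coupling this is due to Eliasson \cite{Eli97} (pure point spectrum) and to Cao, Shi, and Zhang \cite{CSZ26}. Ge and Jitomirskaya \cite{GJ26} recently treated the whole regime of positive exponent. These proofs use that only boundedly many phases, modulo the shift, are resonant at a given energy. For $d\ge2$ the resonant phases fill a hypersurface, and the localization results that we know of \cite{CS89,BG00,Bou05,GSV16} all remove frequencies, even at large coupling.

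Theorem~\ref{thm:main} settles the problem for trigonometric polynomials in any number of frequencies. It does not cover general analytic potentials, because we use phases with large imaginary part. Nor does it cover operators whose exponent vanishes on part of the spectrum.

We follow the scheme of \cite{BG00}, in which large deviations and semialgebraic approximation lead to an elimination of double resonances. Since $\omega$ cannot move, the elimination has to be done differently. We continue a double resonance along the Riemann surface of the eigenvalues of a box of size $N$, up to a complex phase at which it is visibly impossible. Each step of the continuation weakens the resonance by a power of $\log N$, and we show that $(\log N)^{0.7}$ steps suffice (Proposition~\ref{prop:elimination}). For this we need a typical eigenvalue to have only $(\log\log N)^C$ resonant locations (Proposition~\ref{prop:structure}). That bound comes from a large deviations estimate on individual complex lines (Proposition~\ref{prop:lines}), which prevents an eigenvalue from being constant in any direction. The continuation arguments are in the spirit of Gonchar's quasianalyticity for rapid rational approximation \cite{Gon68}. The use of resultants, and of Jensen averages together with the Avalanche Principle, goes back to Goldstein and Schlag \cite{GS08}. As in \cite{GJ26}, our characteristic polynomial is the trace of the transfer matrix.

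Section~\ref{sec:transfer} collects the facts about transfer matrices, some of which are proved in the Appendix. The estimate on lines occupies Section~\ref{sec:lines}. Resonances are counted in Sections~\ref{sec:counting} and~\ref{sec:structure}, and eliminated in Section~\ref{sec:elimination}. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Properties of the Transfer Matrix}\label{sec:transfer}

Write $V(\theta)=\sum_{n\in S}\hat V_ne^{2\pi in\cdot\theta}$, with $\hat V_n\ne0$ and $S=-S$. The hypothesis excludes constant $V$. We may assume that $S$ spans $\R^d$. Otherwise $V(x)=\tilde V(Bx)$, where the rows of $B$ form a basis of the lattice generated by $S$. The vector $B\omega$ is again Diophantine, and $B$ preserves Haar measure.

Constants $c,C$ depend only on $V$ and $\omega$, and so does the meaning of ``large''. We omit integer parts. We write $\Delta(E,R)$ for a disk in $\C$ and $dA$ for area.

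For $\theta=x+iy\in\C^d$, $E\in\C$, and an interval $J=[p,q]\subset\Z$, let
\[
  M_J(\theta,E)=\prod_{j=q}^{p}\begin{bmatrix}E-V(\theta+j\omega)&-1\\1&0\end{bmatrix},\qquad
  L_k(y,E)=\frac1k\int_{\T^d}\log\norm{M_{[1,k]}(x+iy,E)}\,dx.
\]
Let $L(y,E)=\inf_kL_k(y,E)$ and $L(E)=L(0,E)$. We also regard $L$ as a function of $(\theta,E)$. The exponent is continuous on $\R$ \cite{GS01}, so $\gamma:=\inf_\R L>0$. Set
\[
  T=T(y)=10+10\sum_{n\in S}|\hat V_n|e^{-2\pi n\cdot y},\qquad h=h(\theta,E)=\log\max(T,|E|).
\]
Note that $\log T\simeq1+|y|$. The following estimates are standard for bounded $h$. Their uniformity is verified in the Appendix.

\begin{proposition}\label{prop:basic}
  There is $\sigma\in(0,1/10)$ such that the following hold for all $(y,E)$.
  \begin{enumerate}
  \item[(a)] $L$ is plurisubharmonic in $(\theta,E)$ and convex in $y$. Moreover $L\ge\gamma$ and $|L-h|\le C$. In particular $L\simeq h$, and $L$ is Lipschitz in $y$.
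  \item[(b)] For large $k$ we have $\log\norm{M_{[1,k]}}\le kL(1+k^{-\sigma})$ for all $x$, and
    \[
      \mes\{x:\log\norm{M_{[1,k]}(x+iy,E)}<kL(1-k^{-\sigma})\}\le e^{-k^\sigma}.
    \]
  \item[(c)] If $t\ge Ch^2$, then changing $(y,E)$ by at most $e^{-t}$ changes $L$ by a factor $1+O(t^{-\sigma/2})$.
  \end{enumerate}
\end{proposition}

A \emph{word} $J$ is a concatenation of at most four intervals of sites, and $M_J$ is the corresponding product. Subwords consist of consecutive letters. After decreasing $\sigma$, the upper bound in (b) holds for all long words. Thus the \emph{defect}
\[
  D_J(\theta,E)=1+|J|^{-\sigma}-\frac{\log\norm{M_J(\theta,E)}}{|J|L}
\]
is continuous and takes values in $[0,2]$. If $J'$ is a subword of $J$, then
\begin{equation}\label{eq:monotone}
  |J|D_J\ge|J'|D_{J'}-C|J|^{1-\sigma}.
\end{equation}
We call $J$ \emph{resonant} at $(\theta,E)$ if $D_J\ge1/100$. An \emph{$\ell$-block} is a word whose length lies in $[2\ell,4\ell]$. For an $\ell$-block, $\log\norm{M_J}$ is locally Lipschitz in $(\theta,E)$ with constant $e^{Ch\ell}$. So if $h\le\sqrt\ell$, a perturbation of size $O(e^{-\ell^2})$ changes its defect by $o(1)$. We use this without comment.

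For an interval $J$, the polynomial $\tr M_J(\theta,\cdot)$ is the characteristic polynomial of the restriction of $H$ to $J$ with the boundary condition $u(n+|J|)=iu(n)$. Its zeros are simple when $\theta$ is real, by Floquet theory. They always lie within distance $2$ of the numbers $V(\theta+j\omega)$, $j\in J$, by Gershgorin's theorem.

We recall the Avalanche Principle (\cite[Prop.~2.2]{GS01}; for complex matrices see \cite[Sec.~2.2]{GSV16}). Let $A_1,\dots,A_m\in SL_2(\C)$ satisfy $\norm{A_i}\ge\mu>m$ and $\norm{A_{i+1}}\norm{A_i}<\mu^{1/2}\norm{A_{i+1}A_i}$. Then
\[
  \log\norm{A_m\cdots A_1}=\sum_{i=1}^{m-1}\log\norm{A_{i+1}A_i}-\sum_{i=2}^{m-1}\log\norm{A_i}+O(m/\mu).
\]

\begin{lemma}\label{lem:AP}
  Let $\ell\ge\log^2|J|$ be large. Cut the word $J$ into pieces $B_1,\dots,B_m$, $m\ge2$, with lengths in $[\ell,2\ell]$, and let $P_i=B_iB_{i+1}$. If $D_{P_i}\le1/50$ for $i<m$, then
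  \begin{gather}
    \log\norm{M_J}=\sum_{i<m}\log\norm{M_{P_i}}-\sum_{1<i<m}\log\norm{M_{B_i}}+O(e^{-\gamma\ell/2}),\label{eq:AP}\\
    |J|D_J\le\sum_{i<m}|P_i|D_{P_i}+C|J|\ell^{-\sigma}.\label{eq:APdefect}
  \end{gather}
  If $J$ is an interval and the cyclic pair $P_m=B_mB_1$ also has defect at most $1/50$, then \eqref{eq:AP} holds for $\log|\tr M_J|$, with both sums over $1\le i\le m$.
\end{lemma}
\begin{proof}
  By the uniform upper bound, the Avalanche Principle applies with $\mu=e^{0.9\ell L}$. The same bound, applied to the $B_i$, gives \eqref{eq:APdefect}. For the trace, subtract the formulas for $JJ$ and $J$ and use $M^2=(\tr M)M-I$.
\end{proof}

The next elementary inequality is a variant of \cite[Lem.~3.1]{GJ26}.

\begin{lemma}\label{lem:peak}
  If $A,B\in SL_2(\C)$ and $U\in\C^2$, then
  \[
    \norm{BA}\,|U|\le\norm A\,|BU|+\norm B\,|A^{-1}U|.
  \]
\end{lemma}
\begin{proof}
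  Let $U,W$ be orthonormal. Then $BA=(BU)(U^*A)+(BW)(W^*A)$. Also $|W^*A|=|A^{-1}U|$, because $\det(U,Az)=\det(A^{-1}U,z)$ for all $z$.
\end{proof}

We need two facts on semialgebraic sets in a fixed number of variables; see \cite[Ch.~9]{Bou05}. First, quantifier elimination increases the degree polynomially, and the number of connected components is polynomial in the degree. Second \cite[Cor.~9.7]{Bou05}, if $\mathcal S\subset[0,1]^d$ has degree $B$ and $\log B\ll\log n<\log(1/\mes\mathcal S)$, then any $n$ consecutive points of an orbit of the shift by $\omega$ visit $\mathcal S$ at most $n^{1-c}$ times. As in \cite{BKV17}, we get semialgebraic sets by approximating the entries of the transfer matrix.

\begin{lemma}\label{lem:sublinear}
  There is $b>0$ with the following property. If $n$ is large and $h\le n^b$, then all but $n^{1-2b}$ of any $n$ consecutive sites $j$ satisfy $D_{[j,j+k-1]}\le3k^{-\sigma}$ for every $k\in[n^{b/2},n^b]$.
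\end{lemma}
\begin{proof}
  Approximate the entries of $M_{[0,k-1]}(\cdot+iy,E)$ on $[0,1]^d$, to within $1$, by Taylor polynomials of degree $O(h^2k^2)$. By Proposition~\ref{prop:basic}(b), the exceptional phases lie in a semialgebraic set of degree $n^{Cb}$ and measure at most $\exp(-n^{b\sigma/3})$. Take $b$ small.
\end{proof}

\section{Large Deviations on Lines}\label{sec:lines}

We consider two kinds of curves $\Gamma:\C\to\C^{d+1}$, namely
\begin{equation}\label{eq:curves}
  \Gamma(z)=(\theta_0+z\mathbf e,E_0)\qquad\text{and}\qquad\Gamma(z)=(\theta_0,E_0+e^{iz}).
\end{equation}
Here $\mathbf e\in\R^d$ is a unit vector, $y_0=\Im\theta_0$, and $|E_0|\le T(y_0)$. The point of the next result is that no phases are excluded.

\begin{proposition}\label{prop:lines}
  There are $\delta,\tau_*\in(0,1/100)$ such that the following holds. Let $I$ be a word of large length $n$ and let $h(\theta_0,E_0)\le n^\delta$. Suppose that at some point $(\theta,E)=\Gamma(z_*)$ with $|z_*|\le n^{2\delta}$ we have
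  \begin{equation}\label{eq:top}
    h\ge1/\tau_*,\qquad|E-V(\theta+j\omega)|\ge e^{(1-\tau_*)h}\quad\text{for all $j$ in $I$}.
  \end{equation}
  Then $\int_{|z|\le n^{2\delta}}D_I(\Gamma(z))\,dA\le n^{-20\delta}$.
\end{proposition}
\begin{proof}
  Let $\tau$ be a small constant, chosen below, and let $\tau_*=\tau^2$. The constants $c,C$ in this proof do not depend on $\tau$. Put $\varrho(z)=1+|y_0+\mathbf e\Im z|$ for the first curve and $\varrho(z)=1+|\Im z|$ for the second. Let $B(z,s)=\Delta(z,s\varrho(z))$.

  There is $r=r(\tau)<10^{-3}$ such that $L\circ\Gamma$ varies by a factor at most $1+\tau^2$ on every $B(z,20r)$. For the first curve this holds because $L$ is Lipschitz in $y$ and $L\ge c\varrho$. For the second curve we have $L=\log\max(T,e^{-\Im z})+O(1)$, which suffices when $-\Im z$ or $T$ is large. In the remaining range $E$ varies by $O_\tau(r)$ in a bounded set, and we use the continuity of $L$.

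  Hence on $B(z,20r)$ the defect of a long word $J$ is within $C\tau^2$ of a nonnegative superharmonic function. By the mean value inequality and comparison with a logarithm,
  \begin{equation}\label{eq:harnack}
    \inf_{B(z,s')}D_J\ge\frac c{1+\log(s'/s)}\avg_{B(z,s)}D_J-C\tau^2,\qquad s\le s'\le r.
  \end{equation}
  Let $\mathsf d(z)$ be the distance from $z$ to $z_*$ in the metric $|dz|/\varrho$. Since $\varrho$ is $1$-Lipschitz, volume grows at most exponentially in this metric. Define
  \[
    A=\frac1{\tau r},\qquad d\mu=e^{-A\mathsf d}\varrho^{-2}\,dA(z).
  \]
  For small $\tau$ we have $\mu(\C)\le C$.

  \emph{Step 1.} We claim that every long subword $J$ of $I$ satisfies
  \begin{equation}\label{eq:weak}
    \int D_J\,d\mu\le C\int\min(D_J,\tau)\,d\mu.
  \end{equation}
  Let $Z$ be the set of $z$ such that $\avg_{B(z,s)}D_J\ge\tau$ for some $s\in[1/A,5/A]$.

  Suppose $z\notin Z$ and $D_J(z)>\tau$. Take the largest $s\le1/A$ with $\avg_{B(z,s)}D_J\ge\tau$. Then the average over $B(z,5s)$ is less than $\tau$, while $D_J\ge c\tau$ on $B(z,s)$ by \eqref{eq:harnack}. The density of $\mu$ is comparable to a constant on $B(z,5s)$, so
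  \[
    \int_{B(z,5s)}D_J\,d\mu\le C\int_{B(z,s)}\min(D_J,\tau)\,d\mu.
  \]
  Vitali's covering lemma, applied to compact sets of such points, bounds their contribution to \eqref{eq:weak}.

  Suppose $z\in Z$. Then $D_J\ge\tau^{3/2}$ on $B(z,r)$ by \eqref{eq:harnack}. On the other hand \eqref{eq:top} gives $\log\norm{M_J}\ge|J|((1-\tau_*)h-C)$ at $z_*$, so $D_J(z_*)\le C\tau^2$. Thus $z_*\notin B(z,r)$. It follows that $\mathsf d\le\mathsf d(z)-cr$ on a fixed proportion of $B(z,r)$, whence
  \[
    e^{-A\mathsf d(z)}\le C\tau^{-3/2}e^{-c/\tau}\avg_{B(z,r)}\bigl(\min(D_J,\tau)e^{-A\mathsf d}\bigr).
  \]
  Integrating over $Z$ gives $\mu(Z)\le C\int\min(D_J,\tau)\,d\mu$. As $D_J\le2$, this proves \eqref{eq:weak}.

  \emph{Step 2.} Cut $J$ as in Lemma~\ref{lem:AP} with $\ell=\tau|J|$. At every point,
  \[
    |J|\min(D_J,\tau)\le C\sum_i|P_i|D_{P_i}+C|J|\ell^{-\sigma}.
  \]
  This is trivial if some $P_i$ is resonant, and follows from \eqref{eq:APdefect} otherwise. Combine it with \eqref{eq:weak} and iterate, starting from $I$ and stopping at words of length at most $n^b$. There are at most $g=1+\log n/\log(1/(4\tau))$ generations. The final words have length at least $\tau n^b$, and each letter lies in at most $2^g$ of them. Those that are not intervals have total length at most $C2^gn^b$. To the others we apply Lemma~\ref{lem:sublinear} wherever $h\le n^b$. We get
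  \[
    \int D_I\,d\mu\le C^g\bigl(n^{-b\sigma/2}+\mu\{h>n^b\}\bigr).
  \]
  Both $h$ and $\varrho$ are at most $C(n^\delta+|z|)$. So for $\delta<b/10$ we have $\mathsf d\ge\frac b2\log n$ on $\{h>n^b\}$. We now fix $\tau$ so small that $\mu\{h>n^b\}\le1/n$ and $C^g\le n^{b\sigma/8}$. Then $\int D_I\,d\mu\le n^{-b\sigma/4}$.

  Finally, $\mathsf d\le C\delta\log n$ on the disk $|z|\le n^{2\delta}$: move vertically to height $Cn^{2\delta}$, then horizontally, then back down. Thus the density of $\mu$ on this disk is at least $n^{-CA\delta}$, and it remains to take $\delta$ small.
\end{proof}

From now on $\kappa=\sigma\delta/4$ and $a=\delta^2/100$.

\begin{corollary}\label{cor:energy}
  Let $J$ be a word of large length $n$ made of at most two intervals. Suppose that $h\le n^{\delta/4}$, $|E|\le T$, and $D_J(\theta,E)\ge n^{-\kappa}$. Then:
  \begin{enumerate}
  \item[(a)] $\tr M_J(\theta,\cdot)$ has a zero within $e^{-n^\delta}$ of $E$;
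  \item[(b)] $J$ contains a resonant $\ell$-block for every $\ell\in[\log^2n,n^\delta]$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Apply Proposition~\ref{prop:lines} to $J$ and $JJ$, with the second curve in \eqref{eq:curves} and $z_*=-in^{2\delta}$. We obtain $E'$ with $|E'-E|\le\exp(-n^{2\delta}/2)$ and $D_J+D_{JJ}\le2n^{-20\delta}$ at $E'$. On $\Delta(E,e^{-n^\delta})$ the exponent $L$ varies by a factor $1+O(n^{-2\kappa})$. Hence
  \[
    \log|\tr M_J|\le nL(1+Cn^{-2\kappa})
  \]
  on this disk. By $M^2=(\tr M)M-I$, we have $\log|\tr M_J|\ge nL(1-Cn^{-2\kappa})$ at $E'$. If the disk contained no zero, Harnack's inequality would give the same lower bound at $E$, contrary to $D_J\ge n^{-\kappa}$. This proves (a).

  If (b) failed, then \eqref{eq:AP} would hold at both $E$ and $E'$. The two values of $\log\norm{M_J}$ would then differ by $O(1)$, which is the same contradiction.
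\end{proof}

Call a function $\lambda$ \emph{$\ell$-admissible} at $\theta_0$ if $|y_0|\le\ell^a$, and $\lambda$ is holomorphic with $|\lambda|\le T(y_0)$ on the complex ball of radius $e^{-\ell^a}$ about $\theta_0$. Let $\cU_\ell$ be the real ball of radius $e^{-\ell^{3a}}$ about $0$. On $\theta_0+2\cU_\ell$ the first two derivatives of $\lambda$ are at most $e^{C\ell^a}$, and $L(\theta,\lambda(\theta))$ varies by a factor $1+o(1)$.

\begin{proposition}\label{prop:noflat}
  Let $\ell$ be large, let $\lambda$ be $\ell$-admissible at $\theta_0$, and let the interval $J$ be an $\ell$-block. If $D_J(\theta,\lambda(\theta))\ge10^{-3}$ on $\theta_0+\cU_\ell$, then for every unit vector $\mathbf e\in\R^d$,
  \[
    \sup_{\theta_0+\cU_\ell}|\partial_{\mathbf e}\lambda|>\exp(-\ell^{\delta/4}).
  \]
\end{proposition}
\begin{proof}
  Suppose not. Let $\rho=e^{-\ell^{3a}}$, $k=\ell^{\delta/8}$, and $t=k^\delta$, so that $t\gg\ell^{3a}$. A trigonometric polynomial with frequencies in $S$ and largest coefficient $1$ is smaller than $\epsilon$ only on a set of measure at most $C\epsilon^c$. Hence there is $\theta_1\in\theta_0+\frac12\cU_\ell$ with
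  \[
    |V(\theta_1+it\mathbf e+j\omega)|\ge\rho^C\,T(y_0+t\mathbf e),\qquad j\in J.
  \]
  Let $E_0=\lambda(\theta_1)$ and $\Gamma(z)=(\theta_1+z\mathbf e,E_0)$. Since $\log T(y_0+t\mathbf e)\simeq t$, condition \eqref{eq:top} holds at $z_*=it$. So every $k$-block $P\subset J$ satisfies
  \begin{equation}\label{eq:small}
    \int_{|z|\le1}D_P(\Gamma(z))\,dA\le k^{-20\delta}.
  \end{equation}

  For real $|z|\le\rho/2$ we have $|\lambda(\theta_1+z\mathbf e)-E_0|\le e^{-k^2}$. By Corollary~\ref{cor:energy}(b), some $k$-block in $J$ has defect at least $1/200$ at $\Gamma(z)$. One block $P$ does so on a set $F\subset\R$ of measure at least $\rho/\ell^2$.

  Let $s=k^{-2\delta}$. Since $L$ is Lipschitz in $y$, on $\Delta(0,2s)$ the function $D_P\circ\Gamma$ is within $Cs$ of a nonnegative superharmonic function. The capacity of $F$ is at least $\frac14\mes F$. So the harmonic measure of $F$ in this disk, seen from any point of $\Delta(0,s)$, is at least $c\ell^{-3a}\ge k^{-\delta}$. Thus $D_P\ge ck^{-\delta}$ on $\Delta(0,s)$, and the integral in \eqref{eq:small} is at least $ck^{-5\delta}$. This is a contradiction.
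\end{proof}

\section{Counting Resonances}\label{sec:counting}

We first bound the set of translations for which a resonance persists along a given graph.

\begin{lemma}\label{lem:translations}
  Let $\ell$ be large, let $\lambda$ be $\ell$-admissible at $\theta_0$, and let the interval $J$ be an $\ell$-block containing $0$. The set of $\beta\in[0,1]^d$ such that
  \begin{equation}\label{eq:persist}
    D_J(\theta+\beta,\lambda(\theta))\ge1/200\quad\text{for all }\theta\in\theta_0+2\cU_\ell
  \end{equation}
  is covered by $\ell^C$ balls of radius $\eta=\exp(-\ell^{\delta/2})$.
\end{lemma}
\begin{proof}
  Freeze $L$ at $(\theta_0,\lambda(\theta_0))$. Replace $\lambda$ and the entries of $M_J$ by Taylor polynomials of degree $\ell^C$, and eliminate the quantifier. We get a semialgebraic set of degree $\ell^C$ which contains our set, and on which \eqref{eq:persist} holds with $1/400$. It has at most $\ell^C$ components.

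  Suppose that one component is not contained in a ball of radius $\eta$. Then it contains a path $\beta(s)$, $0\le s\le1$, which stays within $\eta$ of $\beta=\beta(0)$ and ends at $\beta-\eta\mathbf e$ for a unit vector $\mathbf e$. Fix $\theta\in\theta_0+\cU_\ell$ and let $E(s)=\lambda(\theta+\beta-\beta(s))$. Then $D_J(\theta+\beta,E(s))\ge1/400$. By Corollary~\ref{cor:energy}(a), the continuous curve $E(s)$ stays in a union of $4\ell$ disks of radius $e^{-\ell^\delta}$. Therefore $|\lambda(\theta+\eta\mathbf e)-\lambda(\theta)|\le8\ell e^{-\ell^\delta}$, and Taylor's formula gives
  \[
    |\partial_{\mathbf e}\lambda(\theta)|\le8\ell e^{-\ell^\delta}/\eta+\eta e^{C\ell^a}<\exp(-\ell^{\delta/4}).
  \]
  This contradicts Proposition~\ref{prop:noflat} for $\lambda(\cdot-\beta)$ at $\theta_0+\beta$.
\end{proof}

For most phases, all resonances do persist along the eigenvalue branches.

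\begin{lemma}\label{lem:generic}
  Let $n$ be large, $|y|\le n$, and $0<\epsilon<1$. For $x$ outside a set of measure at most $\epsilon$, the following hold on the complex ball of radius $\epsilon n^{-C}$ about $x+iy$, for all intervals $I,J\subset[-n,n]$. The zeros $\lambda(\theta)$ of $\tr M_I$ and $\lambda'(\theta)$ of $\tr M_J$ are simple and holomorphic. Each of the functions
  \[
    \log\norm{M_J(\theta,\lambda(\theta))},\qquad\log\bigl(|\lambda(\theta)-\lambda'(\theta)|+e^{-n}\bigr)
  \]
  varies by at most $C$.
\end{lemma}
\begin{proof}
  Let $p\not\equiv0$ be a trigonometric polynomial of degree $D$, and let $\rho\le1$. We claim that the set $F$ of $x$ for which $p$ has a zero within $\rho$ of $x+iy$ has measure at most $CD\rho$.

  For $x\in F$, Lelong's inequality shows that the Riesz measure of $\log|p|$ gives mass at least $c\rho^{2d-2}$ to the ball of radius $2\rho$ about $x+iy$. The average of $\log|p|$ over $x$ is convex and $CD$-Lipschitz in $y$. So the slab $|\Im\theta-y|\le2\rho$ has mass at most $CD\rho^{d-1}$. Integrating over $x$ gives $\rho^{2d-2}\mes F\le C\rho^d\cdot D\rho^{d-1}$, as claimed.

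  Apply the claim to the discriminants of the traces and to the products
  \[
    \prod_\lambda\bigl(f(\theta,\lambda)-c_1\bigr),\qquad\prod_{\lambda,\lambda'}(\lambda-\lambda'-c_2),
  \]
  where $f$ is an entry of $M_J$. The constants $c_1,c_2\in[0,e^{-n}]$ are chosen so that the products do not vanish identically. These are $n^C$ trigonometric polynomials of degree at most $Cn^2$. So for $x$ outside a set of measure $\epsilon$, none of them vanishes on the ball of radius $\rho=\epsilon n^{-C}$.

  For each factor $\varphi$, the function $Cn^2-\log|\varphi|$ is then positive and pluriharmonic on that ball. Apply Harnack's inequality on the concentric ball of radius $\rho n^{-2}$. It shows that $\log(|\varphi|+1)$ and $\log(|\varphi|+e^{-n})$ vary by at most $C$ there, which gives the result.
\end{proof}

We also need to count eigenvalues in small disks. For fixed $\theta$, let $Z_I(E,R)$ be the number of zeros of $\tr M_I$ in $\Delta(E,R)$. Let $\cM_J(E,R)$ be the mass of this disk for the Riesz measure of $\log\norm{M_J(\theta,\cdot)}$, normalized so that $\cM_J\le|J|$.

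\begin{lemma}\label{lem:zeros}
  Let $\ell$ be large, $h\le\ell^{2a}$, $|E|\le T/2$, $\ell'=\ell^{3/\delta}$, and $R=e^{-\ell^2}$. Let $I$ be an interval with $3\ell'\le|I|\le e^{\ell^a}$. Cut it into pieces with lengths in $[\ell',2\ell']$, with pairs $P_i$ that include the cyclic one. Then
  \begin{equation}\label{eq:zeros}
    Z_I(E,R)+\cM_I(E,R)\le C+C\sideset{}{'}\sum_i\cM_{P_i}(E,8R),
  \end{equation}
  where the sum is over the pairs that contain an $\ell$-block resonant at $E$. In particular, if an interval $I$ with $|I|\le e^{\ell^a}$ contains at most $K$ resonant $\ell$-blocks, then the left side is at most $C(K+1)\ell'$.
\end{lemma}
\begin{proof}
  By Corollary~\ref{cor:energy}(a), the energies near $E$ at which some $P_i$ is resonant lie in disks of total radius $C|I|e^{-\ell^3}\ll R$. Choose two circles about $E$ that avoid these disks, with radii in $[R,2R]$ and $[4R,8R]$. On both circles Lemma~\ref{lem:AP} applies to $\log\norm{M_I}$ and to $\log|\tr M_I|$.

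  Subtract the average over the inner circle from the average over the outer one. By Jensen's formula, for a subharmonic function this difference lies between $\log2$ times the mass of $\Delta(E,R)$ and $\log8$ times the mass of $\Delta(E,8R)$. The terms $-\log\norm{M_{B_i}}$ make a nonpositive contribution. If $P_i$ contains no resonant $\ell$-block, then \eqref{eq:AP} at scale $\ell$ shows that $\log\norm{M_{P_i}}$ varies by $O(e^{-\gamma\ell/2})$ on $\Delta(E,8R)$. All such pairs together contribute at most $1$. This proves \eqref{eq:zeros}.

  The last assertion follows from $\cM_{P_i}\le4\ell'$. It is trivial when $|I|<3\ell'$.
\end{proof}

\section{Structure of Typical Eigenvalues}\label{sec:structure}

Let $N$ be large. We write $X\lessapprox X'$ for $X\le(\log\log N)^CX'$. We use the scales
\begin{gather*}
  k_0=(\log\log N)^{4/a},\qquad k_1=k_0^{6/\delta},\\
  m_0=(\log N)^{2/a},\qquad m_1=m_0^{3/\delta},\qquad m_2=m_1^{3/\delta},
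\end{gather*}
and the height $Y=C_0\log\log N$. The constant $C_0$ is fixed in Lemma~\ref{lem:summit}.

In this section and the next, an \emph{eigenvalue} is a zero of $\tr M_{[1,N]}(\theta,\cdot)$. We view $[1,N]$ as a circle, so that its arcs are words. A site $j$ is a \emph{center} of an eigenvalue $E$ if the arc $j+[-s,s]$ is resonant at $E$ for all $k_0\le s\le m_2$.

An eigenvalue has a solution whose vectors $U_n=(u(n),u(n-1))$ satisfy $U_{n+N}=iU_n$. Call a site where $|U_n|$ is maximal a \emph{peak}. By Lemma~\ref{lem:peak} and the uniform upper bound,
\begin{equation}\label{eq:peak}
  D_J\ge1/4\quad\text{for every long arc $J$ with a peak in its middle third.}
\end{equation}
In particular every peak is a center.

\begin{proposition}\label{prop:structure}
  For $\theta=x+iy$ with $|y|\le3Y$, one can designate some eigenvalues as \emph{good} so that the following hold.
  \begin{enumerate}
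  \item[(a)] For each $y$, the average over $x$ of the number of pairs $(E,j)$, where $E$ is not good and $j$ is a center of $E$, is at most $N(\log N)^{-100}$.
  \item[(b)] A good eigenvalue has $\lessapprox1$ centers, all in $[m_2,N-m_2]$. A site is a center of $\lessapprox1$ good eigenvalues.
  \end{enumerate}
  Moreover, if $E$ is good, then:
  \begin{enumerate}
  \item[(c)] The conclusion of Lemma~\ref{lem:generic}, with $n=2N$, holds on the ball of radius $N^{-C}$ about $\theta$.
  \item[(d)] There is a family $\cJ$ of $\lessapprox\log N$ long intervals in $[1,N]$ with
    \[
      \sum_{J\in\cJ}D_J(\theta,E)\le Y^{-2},
    \]
    whose middle thirds cover all but $\lessapprox1$ sites of $[m_2,N-m_2]$.
  \item[(e)] Every interval $J\subset[1,N]$ with $|J|\ge e^{\sqrt{\log N}}$ and $D_J(\theta,E)\ge(\log N)^{-2}$ contains a resonant interval of length at least $|J|(\log N)^{-3}$.
  \end{enumerate}
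\end{proposition}
\begin{proof}
  Call $\theta$ \emph{generic} if it is not exceptional in Lemma~\ref{lem:generic} with $n=2N$ and $\epsilon=N^{-2}$. Call a site $j$ \emph{typical} if $\theta+j\omega$ is not exceptional with $n=20m_2$ and $\epsilon=\epsilon_N:=\exp(-(\log\log N)^2)$. In the second case the conclusion of the lemma holds on the ball of radius $\rho=\exp(-(\log\log N)^3)$, and $\rho\gg e^{-k_0^a}$.

  \emph{Step 1: good eigenvalues.} Let $\theta$ be generic. The branch through any eigenvalue $E$ is $m_0$-admissible, and resonant $m_0$-blocks in $[1,N]$ persist along it in the sense of \eqref{eq:persist}. The points $j\omega$, $1\le j\le N$, are $N^{-C}$-separated in $\T^d$. So Lemma~\ref{lem:translations} shows that there are at most $m_0^C$ such blocks. Hence $E$ has at most $m_0^C$ centers, and Lemma~\ref{lem:zeros} gives $Z_{[1,N]}(E,e^{-m_0^2})\le m_0^C$.

  If an $m_1$-block is resonant at $E$, then by Corollary~\ref{cor:energy}(a) its trace has a zero within $e^{-m_0^3}$ of $E$. So a given $m_1$-block is resonant for at most $m_0^C$ eigenvalues.

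  Call $E$ good if $\theta$ is generic and every arc that is a resonant $m_1$-block starts at a typical site in $[20m_2,N-20m_2]$. The average in (a) is at most $1+m_0^C(1+\epsilon_NN)$. This proves (a), and (c) is clear. For the rest of the proof we fix a good $E$.

  \emph{Step 2: near one resonant block.} Let $J$ be a resonant $m_1$-block. Its trace has a zero within $e^{-m_0^3}$ of $E$. By typicality this zero extends holomorphically to the ball of radius $\rho$. The resonant $k_0$-blocks within distance $10m_2$ of $J$ persist along it. Since $m_2^{-C}\gg\exp(-k_0^{\delta/2})$, Lemma~\ref{lem:translations} shows that there are $\lessapprox1$ of them. By Lemma~\ref{lem:zeros},
  \begin{equation}\label{eq:local}
    Z_I(E,e^{-k_0^2})+\cM_I(E,e^{-k_0^2})\lessapprox1
  \end{equation}
  for every interval $I$ contained in the $10m_2$-neighborhood of $J$.

  \emph{Step 3: the number of locations.} Let $\cC$ be the set of starting sites of those resonant $k_1$-blocks that lie inside a resonant $m_1$-block. By Corollary~\ref{cor:energy}(b), every resonant $m_1$-block meets $\cC$. We claim that
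  \begin{equation}\label{eq:cluster}
    |\cC|\lessapprox1.
  \end{equation}

  For $j\in\cC$, the interval $I_j=j+[-4m_1,4m_1]$ has defect at least $1/500$ by \eqref{eq:monotone}. So its trace has a zero $\lambda_j$ within $e^{-m_0^3}$ of $E$, and this zero is holomorphic on the ball of radius $\rho$. By genericity, $|\lambda_j-\lambda_{j'}|\le Ce^{-m_0^3}$ on the ball of radius $N^{-C}$. The three circles theorem, applied on lines through $\theta$, gives
  \begin{equation}\label{eq:agree}
    |\lambda_j-\lambda_{j'}|\le e^{-m_0^2}\quad\text{on the ball of radius }\rho/2,\qquad j,j'\in\cC.
  \end{equation}
  Fix one of these functions and call it $\lambda$. The $k_1$-block at $j$ persists along $\lambda_j$ by typicality, and hence along $\lambda$. By Lemma~\ref{lem:translations}, the points $j\omega$, $j\in\cC$, lie in $\lessapprox1$ balls of radius $\eta=e^{-k_0^3}$.

  Consider the sites $j$ that belong to one ball, and let $j_1$ be one of them. Write $(j-j_1)\omega=\beta_j$ modulo $\Z^d$, with $|\beta_j|\le2\eta$. Each function $\theta'\mapsto\lambda_j(\theta'-\beta_j)$ is a branch of zeros of $\tr M_{I_{j_1}}(\theta',\cdot)$. At $\theta'=\theta$ its value is within $e^{-k_0^2}$ of $E$. By \eqref{eq:local} there are only $\lessapprox1$ such branches.

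  Suppose that two sites $j\ne j'$ give the same branch, and put $\zeta=\beta_j-\beta_{j'}$. Then $N^{-C}\le|\zeta|\le4\eta$. By \eqref{eq:agree}, $|\lambda(\cdot+\zeta)-\lambda|\le2e^{-m_0^2}$ on the ball of radius $\rho/4$. So for $\mathbf e=\zeta/|\zeta|$ we have, on $\theta+\cU_{k_1}$,
  \[
    |\partial_{\mathbf e}\lambda|\le N^Ce^{-m_0^2}+C\eta T\rho^{-2}<\exp(-k_1^{\delta/4}).
  \]
  This contradicts Proposition~\ref{prop:noflat}, and \eqref{eq:cluster} follows.

  \emph{Step 4: proof of (b).} A center of $E$ lies within $4m_1$ of $\cC$ and is the midpoint of a resonant $k_0$-block. So Steps 2 and 3 give the first assertion.

  For the second, apply \eqref{eq:zeros} to $[1,N]$ with $\ell=m_1$ and $\ell'=m_2$. The sum has $\lessapprox1$ terms, and each is bounded by \eqref{eq:local}. Thus
  \begin{equation}\label{eq:multiplicity}
    Z_{[1,N]}(E,e^{-m_1^2})\lessapprox1.
  \end{equation}
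  Now consider all good eigenvalues with a given center $j$, and use Corollary~\ref{cor:energy}(a) twice. With $s=k_0^{3/\delta}$, each of them is within $e^{-k_0^3}$ of a zero of $\tr M_{j+[-s,s]}$. So they fall into $\lessapprox1$ groups of diameter at most $2e^{-k_0^3}$. Each of them is also within $e^{-m_1^3}$ of a zero of $\tr M_{j+[-m_2,m_2]}$. By \eqref{eq:local}, one group involves $\lessapprox1$ of these zeros. By \eqref{eq:multiplicity}, each zero accounts for $\lessapprox1$ good eigenvalues.

  \emph{Step 5: proof of (d).} Let $\cC'$ consist of $\cC$ and the starting sites of the resonant $k_0$-blocks within distance $2m_2$ of $\cC$. Then $|\cC'|\lessapprox1$. Let $s_0\ge k_1$ be a large power of $\log\log N$. For $j\in[m_2,N-m_2]$, put
  \[
    s(j)=\begin{cases}
      \dist(j,\cC\cup\{0,N\})&\text{if }\dist(j,\cC)\ge m_2,\\
      \dist(j,\cC')&\text{otherwise.}
    \end{cases}
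  \]
  Only $\lessapprox1$ sites have $s(j)<s_0$. For every other site choose an interval $J$ that has $j$ in its middle third, has length $2^i\in[s(j)/4,s(j)/2]$, and starts at a multiple of $2^{i-3}$. Let $\cJ$ be the family of these intervals. It has $O(1+|\cC'|)$ members of each length.

  In the first case $J$ contains no resonant $m_1$-block, and in the second it contains no resonant $k_0$-block. In both cases $D_J<|J|^{-\kappa}$ by Corollary~\ref{cor:energy}(b). So the sum in (d) is at most $C(1+|\cC'|)s_0^{-\kappa}$, which is less than $Y^{-2}$ for a suitable $s_0$.

  \emph{Step 6: proof of (e).} Cut $J$ as in Lemma~\ref{lem:AP} with $\ell=|J|(\log N)^{-3}$. Only $\lessapprox1$ pairs meet $\cC$. The others have defect less than $\ell^{-\kappa}$, by Corollary~\ref{cor:energy}(b). If no pair were resonant, \eqref{eq:APdefect} would give $D_J\lessapprox(\log N)^{-3}$, contrary to the assumption.
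\end{proof}

\section{Elimination of Resonances}\label{sec:elimination}

Fix $\epsilon>0$. An eigenvalue $E$ is \emph{doubly resonant} if there are disjoint intervals $J_1,J_2\subset[1,N]$ with $|J_i|\ge N^\epsilon$ and $D_{J_i}(\theta,E)\ge1/200$.

\begin{proposition}\label{prop:elimination}
  For $N\ge N_0(V,\omega,\epsilon)$, the number of doubly resonant eigenvalues, averaged over the real phases $x\in\T^d$, is at most $N(\log N)^{-1/20}$.
\end{proposition}

Choose a unit vector $\mathbf e\in\R^d$ such that $-n\cdot\mathbf e$ attains its maximum over $S$ at a single point $n_*$. The maximum is positive. We first show that there are no double resonances at height $Y$.

\begin{lemma}\label{lem:summit}
  Let $C_0$ be large and let $\Im\theta=t\mathbf e$ with $Y-1\le t\le Y$. Then a good eigenvalue $E$ does not have two disjoint resonant intervals of length at least $N^{\epsilon/2}$.
\end{lemma}
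\begin{proof}
  On the tube $|\Im\theta'-t\mathbf e|\le2\sqrt d$ we have
  \[
    V(\theta')=\hat V_{n_*}e^{2\pi in_*\cdot\theta'}(1+O(e^{-cY})),\qquad|V(\theta')|\ge e^{cY}.
  \]
  By the Diophantine condition, for large $C_0$ the numbers $V(\theta'+j\omega)$, $|j|\le4m_1$, are $10$-separated. So exactly one zero $\lambda_*(\theta')$ of $\tr M_{[-4m_1,4m_1]}$ lies within $2$ of $V(\theta')$. The function $\lambda_*$ is holomorphic and periodic on the tube. Since $|\lambda_*-V|\le2$, its Fourier coefficient of index $n_*$ on $\T^d+it\mathbf e$ has modulus at least $1$.

  Suppose that $J_1,J_2$ are two such intervals. By Corollary~\ref{cor:energy}, $J_i$ contains a resonant $m_1$-block, and this block contains a site $j_i$ with $|V(\theta+j_i\omega)-E|\le3$. By \eqref{eq:monotone} and Corollary~\ref{cor:energy}(a), the trace for $j_i+[-4m_1,4m_1]$ has a zero within $e^{-m_0^3}$ of $E$. That zero must be $\lambda_*(\theta+j_i\omega)$.

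  By Proposition~\ref{prop:structure}(c), the function $\lambda_*(\cdot+j_1\omega)-\lambda_*(\cdot+j_2\omega)$ is $O(e^{-m_0^3})$ on a ball of radius $N^{-C}$. By the three circles theorem it is at most $e^{-m_0^2}$ on all of $\T^d+it\mathbf e$. Its Fourier coefficient of index $n_*$ now gives
  \[
    |e^{2\pi i(j_1-j_2)n_*\cdot\omega}-1|\le e^{-m_0^2}.
  \]
  As $0<|j_1-j_2|\le N$, this violates the Diophantine condition.
\end{proof}

Next we set up the continuation. Let $\Omega=\Delta(0,3Y)$. For $x\in\T^d$ let $X=X_x$ be the normalization of the curve
\[
  \{(z,E)\in\Omega\times\C:\tr M_{[1,N]}(x+z\mathbf e,E)=0\}.
\]
The projection $\pi:X\to\Omega$ is a branched covering with $N$ sheets, possibly disconnected. We pull back the Euclidean metric, the area, and the Laplacian $\nabla^2$ by $\pi$. Points of $X$ are eigenvalues, so it makes sense to call them good.

The function $L$ is subharmonic on $X$. Let $\nu=\nabla^2L$. The sum of $L$ over the fiber above $z$ is subharmonic on $\C$ and lies between $0$ and $CN(1+|z|)$. So Jensen's formula gives $\nu(X)\lessapprox N$. For each long interval $J$, the function $F_J=LD_J$ is continuous on $X$ and satisfies
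\[
  F_J\ge0,\qquad\nabla^2F_J\le2\nu.
\]

Let $G_r(p,q)$ be the kernel of $(r^{-2}-\nabla^2)^{-1}$ on $X$, with Dirichlet boundary conditions, and put $a_r=G_r\nu$. The function $a_r$ is continuous, because $L$ is continuous and $\nabla^2(a_r+L)=r^{-2}a_r$. The kernel is symmetric, nonnegative, and increasing in $r$. Its sum over a fiber is the corresponding kernel of $\Omega$, so
\begin{equation}\label{eq:bessel}
  G_r(p,q)\le\frac1{2\pi}K_0\Bigl(\frac{|\pi p-\pi q|}r\Bigr),\qquad\int_XG_r(p,q)\,dA(p)\le r^2,
\end{equation}
where $K_0$ is the modified Bessel function. The resolvent identity gives
\begin{equation}\label{eq:resolvent}
  G_{2r}(q,q')\ge\frac3{4r^2}\int_XG_r(q,p)G_r(p,q')\,dA(p).
\end{equation}
We shall use repeatedly that
\begin{equation}\label{eq:super}
  (r^{-2}-\nabla^2)(F_J+2a_r)\ge r^{-2}F_J\ge0.
\end{equation}

Testing the equation for $G=G_r(p,\cdot)$ against $\min(G,s)$ gives
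\begin{equation}\label{eq:energy}
  \int_X|\nabla\min(G,s)|^2\,dA\le s.
\end{equation}
By \eqref{eq:bessel}, the area of $\{G>s\}$ is at most $r^2/s$. It is also at most $CNr^2\log^2(1/s)$ for $s\le1/2$, and at most $CNr^2e^{-cs}$ for $s\ge1/2$. Apply Cauchy--Schwarz on the sets $\{s<G\le2s\}$ for dyadic $s$, using the first area bound when $N^{-2}\le s\le N$ and the others elsewhere. This gives $\int|\nabla G|\,dA\le Cr\log N$. Consequently
\begin{equation}\label{eq:ar}
  \int_Xa_r\,dA\lessapprox Nr^2,\qquad\int_X|\nabla a_r|\,dA\lessapprox Nr\log N.
\end{equation}

Define a map from $X$ to $L^2(X,r^{-2}dA)$ by $\xi_r(q)=\min(G_r(q,\cdot),1)$. By \eqref{eq:energy},
\begin{equation}\label{eq:xi}
  \int_X\norm{\nabla\xi_r}^2\,dA\lessapprox Nr^{-2}.
\end{equation}

From now on $r$ is a power of $2$ with $r_1\le r\le1$, where $r_1\simeq(\log N)^{-3}$. Let $\alpha=(\log N)^{-1.1}$. Call $q\in X$ \emph{safe} if it is good and if, for each such $r$, the measure $r^{-2}G_r(q,p)\,dA(p)$ gives mass at most $1/\log N$ to the points that are not good. Every eigenvalue has a center. So by Proposition~\ref{prop:structure}(a), the formula for the fiber sums of $G_r$, and Markov's inequality, for each fixed $z\in\Omega$ we have
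\begin{equation}\label{eq:safe}
  \int_{\T^d}\#\{q\in\pi^{-1}(z):q\text{ is not safe}\}\,dx\le N(\log N)^{-90}.
\end{equation}

\begin{lemma}\label{lem:concentration}
  There is $\Lambda\lessapprox1$ such that $\norm{\xi_r(q)}\ge1/\Lambda$ whenever $q$ is safe, $|\pi q|\le2Y$, and $a_{2r}(q)\le\alpha$.
\end{lemma}
\begin{proof}
  Take the family $\cJ$ that Proposition~\ref{prop:structure}(d) provides for $q$, and let $Q=\sum_{J\in\cJ}F_J$ on $X$. By \eqref{eq:super} and the maximum principle,
  \[
    r^{-2}\int_XG_r(q,p)Q(p)\,dA(p)\le Q(q)+2|\cJ|a_r(q)=o(1).
  \]
  The measure $r^{-2}G_r(q,p)\,dA(p)$ gives mass at least $c$ to the set $r\le|\pi p-\pi q|\le2r$, and $G_r(q,p)\le1$ on that set. So it gives mass at least $c/2$ to the subset $W$ of good points at which $Q<\gamma/4$.

  Let $p\in W$. By \eqref{eq:peak}, a peak of $p$ cannot lie in the middle third of an interval of $\cJ$. So it is one of the $\lessapprox1$ uncovered sites of $[m_2,N-m_2]$. By Proposition~\ref{prop:structure}(b), $W$ has $\lessapprox1$ points in each fiber. Thus its area is $\lessapprox r^2$, and the lemma follows from Cauchy--Schwarz.
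\end{proof}

Call two safe points $q,q'$ above $\Delta(0,2Y)$ \emph{linked} if, for some $r$,
\[
  a_{2r}(q)\le\alpha,\qquad a_{2r}(q')\le\alpha,\qquad\norm{\xi_r(q)-\xi_r(q')}\le\frac1{2\Lambda}.
\]

\begin{lemma}\label{lem:step}
  Let $q,q'$ be linked. Let $J\subset[1,N]$ be an interval with $|J|\ge N^{\epsilon/2}$ and $D_J(q)\ge1/200$. Then $J$ contains an interval of length at least $|J|(\log N)^{-3}$ that is resonant at $q'$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:concentration} and \eqref{eq:resolvent},
  \[
    G_{2r}(q,q')\ge\tfrac34\langle\xi_r(q),\xi_r(q')\rangle\ge\frac1{4\Lambda^2}.
  \]
  By Proposition~\ref{prop:structure}(c) and Proposition~\ref{prop:basic}(c), we have $F_J\ge c$ on an unbranched disk of radius $N^{-C}$ about $q$. On the boundary of that disk, $G_{2r}(q,\cdot)\le C\log N$ by \eqref{eq:bessel}. So \eqref{eq:super} and the maximum principle give
  \[
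    F_J+2a_{2r}\ge\frac{c\,G_{2r}(q,\cdot)}{\log N}
  \]
  outside the disk. Whether or not $q'$ lies in the disk, we conclude that
  \[
    F_J(q')\ge\frac c{\Lambda^2\log N}-2\alpha\ge\alpha.
  \]
  Since $L\le CY$ on $X$, we get $D_J(q')\ge(\log N)^{-2}$. Now apply Proposition~\ref{prop:structure}(e).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elimination}]
  Choose $x\in\T^d$ and $s,u\in[0,1]$ independently and uniformly. Choose $q(0)$ uniformly in $\pi^{-1}(s)\subset X_x$. Then $q(0)$ is a uniformly chosen eigenvalue at a uniformly distributed real phase. Almost surely the segment $s+it$, $0\le t\le Y$, contains no branch value, and it lifts to a path $q(t)$. For each $t$ the point $q(t)$ is uniform in its fiber. Thus for $\Phi\ge0$,
  \[
    \mathbb E\int_0^Y\Phi(q(t))\,dt\le\frac1N\,\mathbb E\int_X\Phi\,dA.
  \]

  Let $\vartheta=(\log N)^{-20}$. The \emph{grid} consists of $0$ and the points $(i+u)\vartheta\le Y$, $i=0,1,\dots$. Let $\mathcal T_r$ be the set of grid points $t$ with $a_{2r}(q(t))\le\alpha$. These sets increase as $r$ decreases. We claim that, with probability at least $1-(\log N)^{-1/20}$, the following hold for all $r$:
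  \begin{enumerate}
  \item[(i)] $q(t)$ is safe at every grid point $t$;
  \item[(ii)] $\int_0^Y\norm{\partial_t\xi_r(q(t))}^2\,dt\lessapprox(\log N)^{0.1}r^{-2}$;
  \item[(iii)] $\vartheta\,\#(\text{grid}\setminus\mathcal T_r)\lessapprox(\log N)^{0.1}r^2/\alpha$;
  \item[(iv)] $\mathcal T_{r_1}$ is the whole grid.
  \end{enumerate}
  There are only $O(\log\log N)$ values of $r$. So (i), (ii), and (iii) follow by Markov's inequality from \eqref{eq:safe}, \eqref{eq:xi}, and \eqref{eq:ar}, respectively. For (iv), bound the supremum of $a_{2r_1}$ on the path by its mean plus its variation. By \eqref{eq:ar}, the expectation of this is $\lessapprox(\log N)^{-2}$.

  Assume (i)--(iv). By (ii) and (iv), the points $q(t)$ at consecutive grid points are linked. We now construct a much shorter chain of links from $t=0$ to the last grid point.

  We treat $r=1,\frac12,\dots,r_1$ in turn and keep a list of \emph{gaps}. These are the intervals, with endpoints on the grid, that remain to be crossed. At the start there is a single gap, which contains the whole grid. At stage $r$ we first cross every gap that has no interior grid point by a single link, and delete it.

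  In each remaining gap, divide the grid points greedily into consecutive groups so that the variation of $\xi_r(q(t))$ across a group is at most $1/(2\Lambda)$. If there are $m$ groups, then $m-1$ is at most $2\Lambda$ times the variation over the gap. In each group that meets $\mathcal T_r$, link the first point of $\mathcal T_r$ to the last. The intervals that have not been crossed are the new gaps.

  The new gaps have no interior grid points in $\mathcal T_r$. Their endpoints belong to $\mathcal T_r$, except possibly for the two ends of the whole grid. In particular, an old gap with both endpoints in $\mathcal T_{2r}\subset\mathcal T_r$ produces at most $m-1$ new gaps. So the number of new gaps is at most $2+2\Lambda v_r$, where $v_r$ is the total variation of $\xi_r$ over the gaps treated at stage $r$. The number of links made at this stage is at most the number of old gaps plus $2\Lambda v_r$.

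  For $r<1$, each gap treated at stage $r$ has interior grid points, and none of them lies in $\mathcal T_{2r}$. By (iii) these gaps have total length $\lessapprox(\log N)^{0.1}r^2/\alpha$. The same bound is trivial for $r=1$. By (ii) and Cauchy--Schwarz,
  \[
    v_r\lessapprox(\log N)^{0.1}\alpha^{-1/2}=(\log N)^{0.65}.
  \]
  After stage $r_1$ no gap has an interior grid point, by (iv), so each is crossed by one link. Summing over the stages, we obtain a chain of at most $(\log N)^{0.7}$ links.

  Suppose that $q(0)$ is doubly resonant, with intervals $J_1,J_2$. Apply Lemma~\ref{lem:step} to both intervals along the chain. Their lengths never drop below
  \[
    N^\epsilon\exp\bigl(-3(\log N)^{0.7}\log\log N\bigr)\ge N^{\epsilon/2},
  \]
  and they remain disjoint because they only shrink. At the last grid point this contradicts Lemma~\ref{lem:summit}. Hence $q(0)$ is doubly resonant with probability at most $(\log N)^{-1/20}$.
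\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

Let $\epsilon=\delta/5$ and $\ell=N^\epsilon$. Let $\cA_N$ be the set of $x\in\T^d$ for which there is a real $E$, $|E|\le T(0)$, with the following two properties:
\begin{enumerate}
\item[(1)] $D_{[-s,s]}(x,E)\ge1/5$ for all $k_0\le s\le N/8$;
\item[(2)] some interval in $[-N/8,N/8]\setminus[-\ell,\ell]$ is a resonant $\ell$-block at $(x,E)$.
\end{enumerate}

Suppose that $x+j\omega\in\cA_N$ with $j\in[N/4,3N/4]$. By (1) and \eqref{eq:monotone}, we have $D_{[1,N]}(x,E)\ge1/25$. So Corollary~\ref{cor:energy}(a) gives an eigenvalue $E'$ at the phase $x$ with $|E-E'|\le e^{-N^\delta}$. Replacing $E$ by $E'$ changes the defects of long words of length at most $4\ell$ by $o(1)$. Therefore $E'$ is doubly resonant and $j$ is one of its centers.

Count such sites $j$ and integrate over $x$. By Proposition~\ref{prop:structure}(a),(b) and Proposition~\ref{prop:elimination},
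\[
  \mes\cA_N\lessapprox(\log N)^{-1/20}.
\]
This is summable along $N_i=2^{2^i}$. By Borel--Cantelli, almost every $x$ belongs to only finitely many $\cA_{N_i}$. Fix such an $x$.

By Schnol's theorem, the spectral measures of $H(x)$ are carried by those energies in the spectrum that have a nonzero polynomially bounded solution (see \cite[Ch.~2]{CFKS}). Let $E$ be such an energy, let $u$ be such a solution, and put $U_n=(u(n),u(n-1))$. It suffices to prove that $u$ decays at the stated rate.

Lemma~\ref{lem:peak}, applied with $U=U_0$, gives
\[
  \log\norm{M_{[-s,s]}}\le sL(E)(1+o(1)).
\]
So (1) holds for all large $N$, and therefore (2) fails for $N=N_i$ with $i$ large.

Every large $n$ lies in $[N^{1/4},N^{1/2}]$ for some $N=N_i$. The interval $I=[\ell+1,2n]$ contains no resonant $\ell$-block, and $\log^2|I|\le\ell\le|I|^\delta$. By Corollary~\ref{cor:energy}(b),
\[
  \log\norm{M_I}\ge2nL(E)(1-o(1)).
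\]
Lemma~\ref{lem:peak}, now applied with $U=U_n$, gives
\[
  |U_n|\le\frac{\norm{M_{[\ell+1,n-1]}}\,|U_{2n+1}|+\norm{M_{[n,2n]}}\,|U_{\ell+1}|}{\norm{M_I}}\le e^{-nL(E)(1-o(1))}.
\]
The matching lower bound follows from $|U_0|\le\norm{M_{[0,n-1]}}\,|U_n|$ and Proposition~\ref{prop:basic}(b). Negative $n$ are treated in the same way. This proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Appendix}

We use the large deviations theorem in the following form. Let $\varphi$ be plurisubharmonic and $\Z^d$-periodic on $|\Im\theta|<1$, with
\[
  0\le\varphi\le C,\qquad|\varphi(\theta+\omega)-\varphi(\theta)|\le C/k,
\]
and let $\langle\varphi\rangle$ be its mean over $\T^d$. Then there is $\sigma_1=\sigma_1(d,\omega)>0$ such that, for $k\ge k(C,d,\omega)$,
\begin{equation}\label{eq:LDT}
  \mes\{x\in\T^d:|\varphi(x)-\langle\varphi\rangle|>k^{-\sigma_1}\}\le e^{-k^{\sigma_1}}.
\end{equation}
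This is the theorem of \cite{BG00,GS01}. Its proof, as presented in the Appendix of \cite{BKV17}, uses only the properties of $\varphi$ listed here.

The estimate \eqref{eq:LDT} also holds on nearby complex tori, and the mean of $\varphi$ is convex and bounded as a function of $\Im\theta$. So the submean inequality on balls of radius $1/k$ gives
\begin{equation}\label{eq:upper}
  \sup_{\T^d}\varphi\le\langle\varphi\rangle+Ck^{-\sigma_1}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
  (a) $L$ is the decreasing limit of the functions $L_{2^i}$, which are plurisubharmonic and convex in $y$. Clearly $L\le L_k\le h+C$. If $|E|\ge T$, then $|E-V|\ge0.9|E|\ge9$, and so $L\ge\log|E|-C$.

  Let $f_k=\det(E-H_{[1,k]})$ be the upper left entry of $M_{[1,k]}$. If $n$ is a vertex of the convex hull of $S$, then $kn$ is a vertex of the Newton polytope of $f_k$, with a coefficient of modulus $|\hat V_n|^k$. Herman's argument gives
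  \[
    L\ge\log|\hat V_n|-2\pi n\cdot y.
  \]
  Maximizing over the vertices, we get $L\ge\log T-C$. Hence $|L-h|\le C$.

  Let $\Im E\ne0$. For small $|y|$ the function $f_k$ has no zeros. Its winding numbers vanish, as one sees by letting $|\Im E|\to\infty$. So the convex function $y\mapsto\int\log|f_k(x+iy,E)|\,dx$ is constant near $0$, and therefore is minimal at $0$. By the Thouless formula,
  \[
    L(y,E)\ge L(0,E)\ge L(\Re E)\ge\gamma.
  \]
  For real $E$ the bound follows by upper semicontinuity.

  (b) The function $\varphi=(kh)^{-1}\log\norm{M_{[1,k]}(\cdot+iy,E)}$, with $h$ frozen at $(y,E)$, satisfies the hypotheses of \eqref{eq:LDT} with $C$ independent of $(y,E)$. In view of \eqref{eq:upper} and $L\simeq h$, it remains to show that
  \begin{equation}\label{eq:rate}
    0\le L_k-L\le Chk^{-1/2}.
  \end{equation}
  For bounded $h$ this is \cite[Lem.~10.1]{GS01}; see \cite[Sec.~2.3]{GSV16} for complex phases and energies.

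  For large $h$ the usual proof applies directly, because $L_m=h+O(1)$ for every $m$. Take $m=(\log k)^{2/\sigma_1}$. By \eqref{eq:LDT}, outside a set of measure $1/k$ the Avalanche Principle applies, with $\mu=e^{mh/2}$, to the blocks of length $m$ in $[1,2k]$. After integration,
  \[
    L_{k'}=2L_{2m}-L_m+O(hm/k)\qquad\text{for }k'=k,\ 2k.
  \]
  So $|L_k-L_{2k}|\le Chm/k$, and summing over dyadic multiples of $k$ gives \eqref{eq:rate}.

  (c) A perturbation of size $e^{-t}$ changes $L_k$ by at most $e^{Chk-t}$. Apply \eqref{eq:rate} with $k=ct/h\ge\sqrt t$.
\end{proof}

\end{document}
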